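\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{hyperref}
\usepackage{fullpage}

\newcounter{thm} \numberwithin{thm}{section}
\newtheorem{Theorem}[thm]{Theorem}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Corollary}[thm]{Corollary}
\newtheorem*{Claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cont}{\mathfrak{c}}

\begin{document}

\baselineskip=17pt

\title{Sums, products and ratios on sparse graphs with many dilates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\epsilon>0$ there is an integer $k$ such that, for all finite $A,B\subset\C\setminus\{0\}$ and all $G\subset A\times B$,
\begin{align*}
\max\{|A+_GB|,|A+_G2B|,\dots,|A+_GkB|,|A/_GB|\}&\gg_\epsilon |G|^{2/3-\epsilon},\\
\max\{|A+_GB|,|A+_G2B|,\dots,|A+_GkB|,|A\cdot_GB|\}&\gg_\epsilon |G|^{3/5-\epsilon}.
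\end{align*}
The exponent $2/3$ is optimal. For products of three dilated sums we obtain the exponent $1-\epsilon$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A,B\subset\C$ be finite and let $G\subset A\times B$, regarded as a bipartite graph. Write
\[
A+_G\lambda B:=\{a+\lambda b:(a,b)\in G\},
\]
and let $A\cdot_GB$ and $A/_GB$ be the corresponding sets of products and ratios. We seek sum-product estimates which depend only on $|G|$, so that they apply even when $G$ is a matching. Any two of these operations determine an edge up to two choices, which gives the trivial exponent $1/2$. An example of Chang \cite{Chang} shows that the sums, differences and products can simultaneously number $O(|G|^{1/2})$.

Roche-Newton \cite{RN} proved that any real dilate $\lambda\notin\{-1,0,1\}$ forces growth. For real $A$ and $B$,\footnote{We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ if $X\le CY$ for a constant $C$, which may depend on any parameters shown as subscripts. Logarithms are natural, and $[L]=\{1,\dots,L\}$.}
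\begin{equation}\label{RNbound}
\max\{|A+_GB|,|A+_G\lambda B|,|A\cdot_GB|\}\gg|G|^{6/11}.
\end{equation}
His proof rests on the Elekes--Szab\'o bound of Raz, Sharir and de Zeeuw \cite{RSdZ}. The later bound of Solymosi and Zahl \cite{SZ} raises $6/11$ to $7/12$. It is also shown in \cite{RN}, using a construction of Alon, Ruzsa and Solymosi \cite{ARS2}, that the exponent cannot exceed $3/4$, and that it drops to $1/2$ if ratios take the place of products. The Elekes--Szab\'o method sees only three sets at a time, so it gives nothing beyond $7/12$ however many sets are added.

\subsection{Allowing more dilates}

We study what happens when the number of dilates is a large constant. Put
\[
D_k(G):=\max_{\lambda\in[k]}|A+_G\lambda B|.
\]
Our main result determines the limiting exponent for ratios.

\begin{Theorem}\label{thm:ratio}
For every $\epsilon>0$ there is $k$ such that, for all finite $A,B\subset\C$ with $0\notin B$ and all $G\subset A\times B$,
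\begin{equation}\label{ratio}
|A/_GB|\,D_k(G)^2\gg_\epsilon|G|^{2-\epsilon}.
\end{equation}
In particular, $\max\{D_k(G),|A/_GB|\}\gg_\epsilon|G|^{2/3-\epsilon}$.
\end{Theorem}

For no value of $k$ can $2/3$ be increased; see Section \ref{sec:constructions}. When $G=A\times A$, the bound \eqref{ratio} has the shape of Solymosi's inequality $|A/A||A+A|^2\ge|A|^{4-o(1)}$ from \cite{Sol}. Thus that inequality survives on arbitrary graphs once boundedly many dilates are allowed.

For products, the setting of \eqref{RNbound}, we prove the following.

\begin{Theorem}\label{thm:product}
For every $\epsilon>0$ there is $k$ such that, for all finite $A,B\subset\C$ and all $G\subset A\times B$,
\[
|A\cdot_GB|^2D_k(G)^3\gg_\epsilon|G|^{3-\epsilon}.
\]
In particular, $\max\{D_k(G),|A\cdot_GB|\}\gg_\epsilon|G|^{3/5-\epsilon}$.
\end{Theorem}

We do not determine the limiting exponent for products, which now lies between $3/5$ and $3/4$. Since $k$ is large, we also do not improve the three-set bound \eqref{RNbound} itself.

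If the dilated sums are multiplied together, there is essentially no loss.

\begin{Theorem}\label{thm:cubic}
For every $\epsilon>0$ there is $k$ such that every finite $G\subset\C^2$ satisfies
\[
\max_{\lambda,\mu,\nu\in[k]}\big|\{(a+\lambda b)(a+\mu b)(a+\nu b):(a,b)\in G\}\big|\gg_\epsilon|G|^{1-\epsilon}.
\]
\end{Theorem}

\subsection{Pencils and shifted products}

A pencil is a family of concurrent or parallel lines. Given several pencils of $n$ lines whose centres are not all collinear, how many points can lie on a line from each? For four pencils this is a question of Rudnev. Chang and Solymosi \cite{CS} obtained a subquadratic bound. Roche-Newton and Warren \cite{RNW} obtained $O(n^{11/6})$ over $\R$, which becomes $O(n^{12/7})$ using \cite{SZ}. There are examples with $\gg n^{3/2}$ such points for any fixed number of pencils \cite{ARS,RNW}. Theorem \ref{thm:ratio} says that, for the following centres, $3/2$ is the correct exponent in the limit.

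\begin{Corollary}\label{cor:pencils}
For every $\epsilon>0$ there is $k$ with the following property. In $\C^2$, take $n$ lines through the origin and, for each $\lambda\in[k]$, $n$ lines parallel to $x+\lambda y=0$. Then $O_\epsilon(n^{3/2+\epsilon})$ points lie on a line from each of these $k+1$ pencils.
\end{Corollary}

Indeed, at most $n$ of the points lie on $y=0$, and Theorem \ref{thm:ratio} applies to the others. Applying the theorem instead to $\{(ab,a):(a,b)\in G\}$ gives a sharp bound for shifted products.

\begin{Corollary}\label{cor:shift}
For every $\epsilon>0$ there is $k$ such that, for all finite $A,B\subset\C$ with $0\notin A$ and all $G\subset A\times B$,
\[
\max_{\lambda\in[k]}\big|\{a(b+\lambda):(a,b)\in G\}\big|\gg_\epsilon\frac{|G|^{1-\epsilon}}{|B|^{1/2}}.
\]
\end{Corollary}

This exceeds $|G|^{1/2}$ by a power as soon as $|G|\ge|B|^{1+c}$, for any fixed $c>0$ and small enough $\epsilon$.

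\subsection{The method}

Suppose that $G$ consists of rational points of polynomial height, and write $(a,b)=s\cdot(u,v)$ with $u,v$ coprime integers. By the divisor bound, $a+\lambda b$ determines $s$ up to $|G|^{o(1)}$ choices, and \eqref{ratio} follows quickly. For general complex numbers there is no divisor bound, and number fields of large degree do produce new phenomena \cite{BSSZ}.

Our substitute comes from varying $\lambda$. At any one place of a number field, $a+\lambda b$ can be unexpectedly small for only a few of a well-chosen set of dilates. We reveal the numbers one place at a time and average over $\lambda$ to show that these exceptions carry little information. No incidence theorem is used.

Decomposing sets according to valuations has a long history in the sum-product problem; see Chang \cite{Chang2}, Bourgain and Chang \cite{BC}, and P\'alv\"olgyi and Zhelezov \cite{PZ}. The idea of moving a configuration into a number field of uncontrolled degree and partitioning it at every place, randomly at the archimedean ones, is taken from the proof of the weak pinned distance theorem \cite{OAI}. Our guessing procedures are forms of the standard sequential coding argument from information theory.

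\subsection{Outline}

Section \ref{sec:heights} collects facts about heights, and Section \ref{sec:ratio} proves Theorem \ref{thm:ratio}. Section \ref{sec:content} shows that the content of a polynomial can be recovered approximately from one of its values. From this we deduce Theorem \ref{thm:product} in Section \ref{sec:product} and Theorem \ref{thm:cubic} in Section \ref{sec:cubic}. The constructions are in Section \ref{sec:constructions}.

\section{Absolute values and heights}\label{sec:heights}

In all three theorems we may assume that $G\subset K^2$ for a number field $K$. To see this, take the $\Q$-algebra generated by the coordinates of the points of $G$ and by the inverses of all non-zero coordinates and non-zero differences of coordinates. By the Nullstellensatz it has a homomorphism to $\overline\Q$. This is injective on $G$ and does not enlarge any of the sets that we wish to bound below. No constant in this paper depends on $K$.

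For each place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value on $\Q$, and put $w_v=[K_v:\Q_v]/[K:\Q]$. The weights above each place of $\Q$ sum to $1$. The product formula states that
\[
\sum_vw_v\log|x|_v=0\qquad(x\in K^*).
\]
The height of a projective point is
\[
h(x_0:\dots:x_r)=\sum_vw_v\log\max_j|x_j|_v,
\]
and $h(x)=h(1:x)$. For a finitely supported real vector $y=(y_v)$, put $\|y\|=\sum_vw_v|y_v|$. If $\ell(x)=(\log|x|_v)_v$, then $\|\ell(x)\|=2h(x)$.

We use the following standard fact freely; see \cite[Chapter 1]{BG}. If $y_0,\dots,y_s$ are not all zero and are given by fixed integer polynomials in $x_1,\dots,x_r$, then
\[
h(y_0:\dots:y_s)\ll h(x_1)+\dots+h(x_r)+1.
\]

\section{Proof of Theorem \ref{thm:ratio}}\label{sec:ratio}

Fix $0<\delta<1/100$. We begin with an elementary lemma. A \emph{subdistribution} is a non-negative function of total mass at most $1$.

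\begin{Lemma}\label{lem:code}
There is $C=C(\delta)$ with the following property. Let $p,p'$ be probability distributions on a finite set $\mathcal U$. Then there are subdistributions $\alpha$ on $\mathcal U^2$ and $\beta$ on $\mathcal U$ such that, with $\iota=-\log p(U)$ and $\iota'=-\log p'(U')$,
\begin{align}
-\log\alpha(U,U')&\le(1+4\delta)(\iota+\iota')+C\min\{\iota,\iota'\}&&\text{for all }U,U',\label{code1}\\
-\log\big(\alpha(U,U)\beta(U)\big)&\le(1+4\delta)(\iota+\iota')&&\text{when }U'=U.\label{code2}
\end{align}
\end{Lemma}

\begin{proof}
Put $\eta=\delta^{2/\delta}$. Suppose first that all values of $p$ and $p'$ are at most $1-\eta$, so that $\iota,\iota'\ge\eta$. Take
\[
\beta(U)=\sqrt{p(U)p'(U)},\qquad
\alpha(U,U')=(1-\delta\eta)\beta(U)1_{U=U'}+\delta\eta\,p(U)p'(U').
\]
Then \eqref{code1} holds with $C=\eta^{-1}\log(1/(\delta\eta))$. The left side of \eqref{code2} is at most $\iota+\iota'+2\delta\eta$, which suffices.

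Otherwise we may assume that $p(U_0)=1-m$ for some $U_0$, with $m<\eta$. Then $\iota\ge m$ for every $U$. Take
\[
\alpha(U,U')=(1-\delta m)p(U)p'(U')+\delta\min\{p(U),p'(U)\}1_{U=U'\ne U_0}.
\]
Let $\beta(U)=\delta(p(U)+p'(U))$ for $U\ne U_0$, and let $\beta(U_0)=1-\delta(2-p(U_0)-p'(U_0))$. Since $-\log(1-\delta m)\le2\delta\iota$, we have \eqref{code1}. If $U=U'=U_0$, then $-\log\beta(U_0)\le2\delta(\iota+\iota')$, which gives \eqref{code2}. If $U=U'\ne U_0$, then $\alpha(U,U)\beta(U)\ge\delta^2p(U)p'(U)$ and $2\log(1/\delta)=\delta\log(1/\eta)\le\delta\iota$, which again gives \eqref{code2}.
\end{proof}

\subsection{The dilates}

Fix an integer $L\ge4(C+5)/\delta$. Let $J\ge2$ be an integer, to be chosen in terms of $\delta$ and $L$. Define
\[
M_1=1,\qquad M_{i+1}=2^J(2M_i)!\,M_i,\qquad \Lambda=\Big\{1+\sum_{i\in I}M_i:I\subset[L]\Big\},
\]
and put $k=\max\Lambda$. Two elements of $\Lambda$ form an \emph{edge} if their sets $I$ differ in one element. This makes $\Lambda$ an $L$-regular graph with $2^L$ vertices.

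For $P=(a,b)\in G$, write $c_\lambda=c_\lambda(P)=a+\lambda b$ and $t=a/b$. On the line $c_\lambda=0$ every other $c_\mu$ is injective. If half of $G$ lies on these $2^L$ lines, then $D_k(G)\gg_L|G|$ and we are done. Otherwise we delete those points, so that no $c_\lambda$ vanishes on $G$. Put $N=|G|$, which we may assume to be large, and $D=D_k(G)\le N$.

Let $V$ be a finite ordered set of places which contains the archimedean places, the places above $2$, and all places at which some $c_\lambda(P)$ is not a unit. At a finite place $v\in V$, partition $K^*$ into \emph{cells}, namely the cosets of
\[
\{x:|x|_v=1\}\quad\text{if }v\nmid2,\qquad\qquad\{x:|x-1|_v\le2^{-J}\}\quad\text{if }v\mid2.
\]
For a given $P$, an edge $\{\lambda,\mu\}$ \emph{agrees at} $v$ if $c_\lambda$ and $c_\mu$ lie in the same cell.

Now let $v$ be archimedean, and put $x_\lambda=\log|c_\lambda|_v$ and $T=100^{2^L}$. By pigeonholing, there is a least $r\in\{2T^j:0\le j\le4^L\}$ such that no distance $|x_\lambda-x_\mu|$ lies in $(r,Tr]$. The $x_\lambda$ then split into clusters of diameter at most $r$, at mutual distances greater than $Tr$. An edge \emph{agrees at} $v$ if its endpoints belong to the same cluster.

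When an edge disagrees at a place $v$, its \emph{leader} is the endpoint $\mu$ with the larger value of $|c_\mu|_v$, a tie going to the larger index. Agreement and leadership depend on $P$ only through $t$.

\begin{Lemma}\label{lem:leader}
For each $P$ and each $v\in V$, every $\mu\in\Lambda$ leads at most two edges which disagree at $v$.
\end{Lemma}

\begin{proof}
The other endpoint $\lambda$ of such an edge satisfies $c_\lambda=c_\mu\pm M_ib$, and different edges at $\mu$ have different indices $i$. If $v$ is archimedean, then $|c_\lambda|_v<e^{-2}|c_\mu|_v$, so $6/7<|M_ib/c_\mu|_v<8/7$. If $v\mid2$, then $2^{-J}<|M_ib/c_\mu|_v\le1$. In both cases at most one $i$ qualifies.

Suppose that $v$ lies above an odd prime $p$. Then $|c_\lambda|_v<|c_\mu|_v$, so $|M_ib|_v=|c_\mu|_v$. If three indices $i<j<l$ qualify, then $|M_i|_v=|M_j|_v=|M_l|_v$. Subtracting the first two values of $c_\lambda$ gives $|M_j\pm M_i|_v<|M_i|_v$ for some sign. Hence $p$ divides the non-zero integer $M_j/M_i\pm1$, and $p\le2M_j$. But then $p$ divides $M_l/M_j$, a contradiction.
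\end{proof}

\subsection{Cells at the archimedean places}

Fix $P$ and an archimedean $v$. Number the clusters $1,2,\dots$ from right to left. Let $F_j$ be the convex hull of the $j$th cluster, extended by $4^jr$ on each side, and let $F=F(P,v)$ be the union of the $F_j$. Writing $|\cdot|$ for length, we have $|F_j|\le4^{j+1}r$ and $|F|\le6\cdot4^{2^L}r$. The following properties are immediate.
\begin{itemize}
\item[(F1)] If $j'>j$, every point of the $j'$th cluster is at distance at least $|F_j|$ from the complement of $F$.
\item[(F2)] The gaps between the intervals $F_j$ have length at least $|F|$.
\item[(F3)] $|F|\le C_L$, where $C_L$ depends only on $L$.
\end{itemize}

Put $\tau=\delta\log N/C_L$, and choose $J$ so that $(J-1)\delta\log2\ge3C_L$. For each archimedean $v$, independently, take a Poisson process on $\R$ of intensity $\tau w_v$. Its points are called \emph{cuts}. Two elements $x,y\in K^*$ lie in the same \emph{cell} at $v$ if no cut lies between $\log|x|_v$ and $\log|y|_v$. The cuts do not depend on $P$.

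Let $\mathcal A_P$ be the event that no $F(P,v)$ contains a cut at $v$. By (F3),
\begin{equation}\label{probA}
\Pr(\mathcal A_P)\ge N^{-\delta}.
\end{equation}

Call $P$ \emph{separated} if, for every $\lambda\in\Lambda$, no other element of $c_\lambda(G)$ shares the cell of $c_\lambda(P)$ at all $v\in V$. Suppose that $x\in c_\lambda(G)$ shares this cell at all finite places of $V$, and that $\sigma=x/c_\lambda(P)\ne1$. The product formula for $\sigma-1$ gives
\[
0\le-J\log2+\log2+\sum_{v\mid\infty}w_v\big|\log|\sigma|_v\big|.
\]
So the probability that $x$ also shares all the archimedean cells is at most $e^{-\tau(J-1)\log2}\le N^{-3}$. Therefore
\begin{equation}\label{probsep}
\Pr(P\text{ is not separated})\le2^LN^{-2}.
\end{equation}

\subsection{Two guessing procedures}

Let $S_{\lambda,v}=S_{\lambda,v}(P)$ consist of the elements of $c_\lambda(G)$ which share the cell of $c_\lambda(P)$ at every place preceding $v$. Define $\iota_{\lambda,v}\ge0$ by letting $e^{-\iota_{\lambda,v}}$ be the proportion of $S_{\lambda,v}$ which also shares its cell at $v$. These proportions telescope, so
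\begin{equation}\label{telescope}
\sum_{v\in V}\iota_{\lambda,v}\le\log D.
\end{equation}

Fix the cuts and an edge $\{\lambda,\mu\}$. We describe two random procedures. Each runs through $V$ in order and tries to guess the cells of both $c_\lambda(P)$ and $c_\mu(P)$. At each step, the \emph{candidates} are the elements of $c_\lambda(G)$ and of $c_\mu(G)$ consistent with the earlier guesses. Let $p$ and $p'$ be the distributions of the cells of uniformly random candidates for $\lambda$ and $\mu$, and let $\alpha,\beta$ be given by Lemma \ref{lem:code}. A procedure fails if it runs out of candidates or draws the missing mass of a subdistribution.

Procedure I has no input. It draws the pair of cells from $\alpha$.

Procedure II is given $t$. If the edge agrees at $v$, it draws one cell from $\beta$ and uses it for both endpoints. If the edge disagrees, with leader $\mu$ say, it draws independent uniform candidates $x,x'$ for $\mu$. It guesses the cell of $x$ for $\mu$, and the cell of $\rho x'$ for $\lambda$, where $\rho=c_\lambda/c_\mu=(t+\lambda)/(t+\mu)$.

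In the last case, assuming that the earlier guesses were correct, the guess for $\mu$ is correct with probability $e^{-\iota_{\mu,v}}$. Write $e^{-\iota^*_{\lambda,\mu,v}}$ for the probability that the guess for $\lambda$ is correct.

\begin{Claim}
$\E(\iota^*_{\lambda,\mu,v}\mid\mathcal A_P)\le4\,\E(\iota_{\mu,v}\mid\mathcal A_P)$, where the expectations are over the cuts.
\end{Claim}

We first finish the proof assuming the claim. Let $q_1(P)$ and $q_2(P)$ be the probabilities that the two procedures make only correct guesses for $P$. Distinct separated points require distinct sequences of guesses, since $c_\lambda$ and $c_\mu$ determine $P$. Hence
\begin{equation}\label{kraft}
\sum_{P\text{ separated}}q_1(P)\le1,\qquad\sum_{P\text{ separated}}q_2(P)\le|A/_GB|.
\end{equation}

On $\mathcal A_P$, the two values on an agreeing edge lie in the same cell, also at archimedean places. We use \eqref{code2} where the edge agrees and \eqref{code1} where it does not. Together with \eqref{telescope}, this gives
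\begin{equation}\label{cost}
-\log\big(q_1(P)q_2(P)\big)\le(2+8\delta)\log D+\mathcal E_{\lambda,\mu}(P).
\end{equation}
Here $\mathcal E_{\lambda,\mu}(P)$ has one term for each place $v$ where the edge disagrees. This term is $(C+1)\iota_{\mu,v}+\iota^*_{\lambda,\mu,v}$ if $\mu$ is the leader, and is defined symmetrically otherwise.

There are $L2^{L-1}$ edges. By the claim, Lemma \ref{lem:leader} and \eqref{telescope}, the average of $\E(\mathcal E_{\lambda,\mu}(P)\mid\mathcal A_P)$ over the edges is at most
\[
\frac{(C+5)\cdot2\cdot2^L\log N}{L2^{L-1}}\le\delta\log N.
\]
Apply Markov's inequality, \eqref{probA} and \eqref{probsep}. With probability at least $\frac12N^{-\delta}-2^LN^{-2}$, the event $\mathcal A_P$ holds, $P$ is separated, and some edge has $\mathcal E_{\lambda,\mu}(P)\le2\delta\log N$. We can therefore fix the cuts and a single edge so that this happens for every $P$ in a set $G'$ with $|G'|\gg_LN^{1-\delta}$.

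By \eqref{cost}, we have $q_1q_2\ge D^{-2}N^{-10\delta}$ on $G'$. The Cauchy--Schwarz inequality and \eqref{kraft} now give
\[
|G'|D^{-1}N^{-5\delta}\le\sum_{P\in G'}\sqrt{q_1(P)q_2(P)}\le|A/_GB|^{1/2}.
\]
Thus $|A/_GB|D^2\gg_\delta N^{2-12\delta}$, which is \eqref{ratio} when $12\delta\le\epsilon$.

\begin{proof}[Proof of Claim]
At a finite place the cells are cosets, so $\iota^*_{\lambda,\mu,v}=\iota_{\mu,v}$. Let $v$ be archimedean. Condition on $\mathcal A_P$ and on the cuts at earlier places. This fixes $S_{\mu,v}$, and the cuts at $v$ form a Poisson process on $\R\setminus F$.

For $y,z>0$, let $e^{-\phi(y,z)}$ be the proportion of $x\in S_{\mu,v}$ with $-y<\log|x/c_\mu|_v<z$. Then $\phi$ is non-negative, and non-increasing in each variable. Let $Y_\nu$ and $Z_\nu$ be the distances from $x_\nu$ to the nearest cuts on its left and right. Almost surely,
\[
\iota_{\mu,v}=\phi(Y_\mu,Z_\mu),\qquad\iota^*_{\lambda,\mu,v}=\phi(Y_\lambda,Z_\lambda).
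\]
Let $Y'_\nu$ and $Z'_\nu$ be the lengths of $[x_\nu-Y_\nu,x_\nu]\setminus F$ and $[x_\nu,x_\nu+Z_\nu]\setminus F$. For each $\nu$, these are two independent exponential variables of rate $\tau w_v$.

Let $f$ be the length of the interval $F_j$ containing $x_\mu$. Since $\mu$ is the leader, (F1) gives $Z_\lambda\ge f+Z'_\lambda$. On the other hand, $Z_\mu\le f+2Z'_\mu$. This is clear if $[x_\mu,x_\mu+Z_\mu]$ meets no other component of $F$. If it does meet one, then $Z'_\mu\ge|F|$ by (F2), and so $Z_\mu\le Z'_\mu+|F|\le2Z'_\mu$. The same bounds hold on the left.

The density of an exponential variable $Z'$ is everywhere at most twice the density of $2Z'$. Consequently,
\[
\E\phi(Y_\lambda,Z_\lambda)\le\E\phi(f+Y'_\lambda,f+Z'_\lambda)\le4\,\E\phi(f+2Y'_\mu,f+2Z'_\mu)\le4\,\E\phi(Y_\mu,Z_\mu).
\]
This proves the claim, and with it Theorem \ref{thm:ratio}.
\end{proof}

\section{Recovering the content of a polynomial from one value}\label{sec:content}

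The parameters of the previous section are now discarded. For a non-zero polynomial $F=f_0+f_1T+f_2T^2$ over $K$, define its \emph{content} and its height by
\[
\cont(F)=\big(\log\max_j|f_j|_v\big)_v,\qquad h(F)=h(f_0:f_1:f_2).
\]

\begin{Lemma}\label{lem:content}
Let $0<\delta<1$, let $L$ be sufficiently large in terms of $\delta$, and let $J$ and $N$ be sufficiently large in terms of $\delta$ and $L$. Let $(F_\omega)_{\omega\in\Omega}$ be a family of $N$ polynomials over $K$ of degree at most $2$, none with a zero in $[L]$. Then there is a random function $\Phi$, from $K^*$ to finitely supported real vectors, with the following property. For every $\omega\in\Omega$, all but at most $\delta L$ of the indices $i\in[L]$ satisfy
\[
\Pr\Big(\big\|\Phi(F_\omega(i))-\cont(F_\omega)\big\|\le\delta\max\{h(F_\omega),J\}\Big)\ge N^{-\delta}.
\]
\end{Lemma}

\begin{proof}
By the triangle inequality and Lagrange interpolation, there are numbers $m_v\ge0$ with $m:=\sum_vw_vm_v=O_L(1)$ such that every non-zero $F$ of degree at most $2$ satisfies
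\begin{equation}\label{interp}
\begin{aligned}
\log|F(i)|_v&\le\cont(F)_v+m_v&&\text{for all }i\in[L],\\
\log|F(i)|_v&\ge\cont(F)_v-m_v&&\text{for all but at most two }i\in[L].
\end{aligned}
\end{equation}
Indeed, the coefficients of $F$ are rational linear combinations of any three of its values, with numerators and denominators bounded in terms of $L$. We assume that $J\ge60m/\delta^2$.

Choose a finite set of places $V$ supporting all the vectors $(m_v)$, $\cont(F_\omega)$ and $\ell(F_\omega(i))$. Choose a bounded interval $I$ containing all their entries. Take a Poisson process of triples $(v,y,s)\in V\times I\times[0,\infty)$ with intensity $w_v\,dy\,ds$. We call $(v,y)$ a \emph{cut} arriving at time $s$. The \emph{bit} of a vector $z$ at this cut is $1_{z_v>y}$.

\emph{The function $\Phi$.} Put $\xi=\delta^3/1000$ and $\eta=\xi^{1/\xi}$. Given $x\in K^*$, start with the candidate set $S=\Omega$, and treat the cuts in order of arrival. At each cut, let $p$ be the proportion of $\omega'\in S$ for which $\cont(F_{\omega'})$ has the same bit as $\ell(x)$. Guess a bit as follows.
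\begin{itemize}
\item If $p<\eta$, guess the bit of $\ell(x)$ with probability $\xi$, and the opposite bit otherwise.
\item If $p\ge\eta$, guess the opposite bit with probability $\xi(1-p)$, and the bit of $\ell(x)$ otherwise.
\end{itemize}
Then retain only the candidates whose content has the guessed bit.

At the outset, choose an integer $r\in[0,\log_2N+1]$ uniformly at random. Stop as soon as $|S|\le2^r$, or at time $3\log N/(\delta J)$ if that comes first. Let $\Phi(x)$ be the content of a uniformly random remaining candidate, or $0$ if there is none.

\emph{Two events.} Fix $\omega$, and write
\[
F=F_\omega,\qquad H=\max\{h(F),J\},\qquad\tau=\frac{3\log N}{\delta H}.
\]
From now on we consider only the cuts arriving by time $\tau$. Let $\mathcal A$ be the event that none of them has $|y-\cont(F)_v|\le m_v$. Then $\Pr(\mathcal A)\ge e^{-2m\tau}\ge N^{-\delta/10}$.

Let $S^*$ be the set of $\omega'$ whose content has the same bit as $\cont(F)$ at every cut. A given $\omega'$ with $\|\cont(F_{\omega'})-\cont(F)\|>\delta H$ belongs to $S^*$ with probability at most $e^{-\tau\delta H}=N^{-3}$. So the event $\mathcal B$ that $S^*$ contains no such $\omega'$ fails with probability at most $N^{-2}$.

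\emph{The cost of guessing correctly.} Condition on $\mathcal A$. Call a cut \emph{misleading for $i$} if $\ell(F(i))$ and $\cont(F)$ have different bits there. By \eqref{interp}, this requires $\log|F(i)|_v\le y<\cont(F)_v-m_v$, so each cut is misleading for at most two indices. By the product formula, the number $W_i$ of cuts which are misleading for $i$ satisfies
\[
\E(W_i\mid\mathcal A)\le\tau\sum_vw_v\big(\cont(F)_v+m_v-\log|F(i)|_v\big)=\tau(h(F)+m)\le\frac{6\log N}{\delta}.
\]

Ignore the stopping rule for the moment, and consider the run in which every guess is the bit of $\cont(F)$. At each cut, let $e^{-\iota}$ be the proportion of candidates retained. The numbers $\iota$ do not depend on the input, and their sum is at most $\log N$. On input $F(i)$, the \emph{cost} of a cut is minus the logarithm of the probability that it is guessed correctly.

Suppose the cut is not misleading, so that $\iota=-\log p$. Its cost is $\log(1/\xi)\le\xi\iota$ if $p<\eta$, and at most $2\xi(1-p)\le2\xi\iota$ otherwise. Suppose instead that it is misleading, so that $\iota=-\log(1-p)\ge p$. Its cost is at most $2\xi$ if $p<\eta$. Otherwise its cost is $\log(1/\xi)+\iota\le C\iota$, where $C=1+\eta^{-1}\log(1/\xi)$.

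It follows that the total cost, averaged over $i$ and over the cuts conditioned on $\mathcal A$, is at most
\[
\Big(2\xi+\frac{12\xi}{\delta}+\frac{2C}{L}\Big)\log N\le\frac{\delta^2}{10}\log N
\]
when $L$ is large. For all but $\delta L$ indices $i$, the expected total cost is therefore at most $\frac{\delta}{10}\log N$. Fix such an $i$. By Markov's inequality, with unconditional probability at least $\frac12N^{-\delta/10}-N^{-2}$, the cuts satisfy $\mathcal B$ and have total cost at most $\frac\delta5\log N$.

For such cuts, every guess up to time $\tau$ is correct with probability at least $N^{-\delta/5}$. Independently, $|S^*|\le2^r<2|S^*|$ with probability $\gg1/\log N$. If both happen, the procedure stops by time $\tau$ with $S\supset S^*$ and $|S|<2|S^*|$. It then selects a member of $S^*$ with probability at least $1/2$. The product of all these probabilities exceeds $N^{-\delta}$ for large $N$.
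\end{proof}

In the next two sections we use the dilates
\[
\lambda_i=Xi+i^2\qquad(i\in[L]),
\]
where $X$ is an integer which is sufficiently large in terms of $L$ and $J$. In particular, $\log X\ge J$. We take $k=\lambda_L$. The role of $X$ is explained by the next lemma. For a non-constant M\"obius map $\varphi(\lambda)=(p+q\lambda)/(r+s\lambda)$ over $K$, write $h(\varphi)=h(p:q:r:s)$.

\begin{Lemma}\label{lem:mobius}
There is an absolute constant $c_0>0$ such that, for every such $\varphi$, there are at most three indices $i\in[L]$ for which $\varphi(\lambda_i)$ is finite and
\[
h(\varphi(\lambda_i))<c_0\big(h(\varphi)+\log X\big).
\]
\end{Lemma}

\begin{proof}
Suppose that four indices $i<j<l<m$ give finite values of height at most $M$. Since $\varphi$ preserves cross-ratios, the rational number
\[
\frac{(\lambda_i-\lambda_j)(\lambda_l-\lambda_m)}{(\lambda_i-\lambda_l)(\lambda_j-\lambda_m)}
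=\frac{(i-j)(l-m)(X+i+j)(X+l+m)}{(i-l)(j-m)(X+i+l)(X+j+m)}
\]
has height $O(M+1)$. The greatest common divisor of $X+i+j$ and the denominator is at most $2L^4$, so this height is at least $\log(X/(2L^4))$. Thus $\log X\ll M$. Three values determine $\varphi$, and Cramer's rule gives $h(\varphi)\ll M+\log X\ll M$.
\end{proof}

\section{Proof of Theorem \ref{thm:product}}\label{sec:product}

Let $\delta>0$ be small, and choose $L$, $J$ and $X$ as in Section \ref{sec:content}. Put $D=D_k(G)$ and $E=A\cdot_GB$. Any line contains at most $D$ points of $G$. As before, we may therefore discard the points with $ab=0$, or with $a=\pm\lambda_ib$ for some $i$. We may also assume that $|G|\ge32L|E|$, since otherwise the theorem follows from $D\ge|G|^{1/2}$.

We count triples of points on a common hyperbola. Let $\Omega$ be the set of triples $\omega=(P_1,P_2,P_3)\in G^3$, with $P_j=(a_j,b_j)$, such that
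\[
a_1b_1=a_2b_2=a_3b_3=:e
\]
and $a_j+\lambda_ib_j\ne\pm(a_l+\lambda_ib_l)$ for all $j\ne l$ and all $i\in[L]$. A line meets a hyperbola in at most two points, so each $P_j$ excludes at most $4L$ choices of $P_l$. The hyperbolas containing at least $16L$ points of $G$ cover at least half of $G$. H\"older's inequality then gives
\begin{equation}\label{triples}
N:=|\Omega|\gg|G|^3/|E|^2.
\end{equation}
We will show that $N^{1-6\delta}\ll_\delta D^3$, and for this we may assume that $N$ is large.

For $\omega\in\Omega$, put
\[
H(\omega)=h(a_1:b_1:a_2:b_2:a_3:b_3)+\log X.
\]
For $j<l$, consider the polynomials
\begin{equation}\label{factor}
F^\pm_{jl}(T)=(a_j\pm a_l)+(XT+T^2)(b_j\pm b_l)=(a_j\pm a_l)\Big(1\pm\frac{e}{a_ja_l}(XT+T^2)\Big).
\end{equation}
They have no zero in $[L]$, and their heights are at most $2H(\omega)$. The last factor has the same content for both signs, so
\begin{equation}\label{contents}
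\cont(F^-_{jl})-\cont(F^+_{jl})=\ell(g_{jl}),\qquad\text{where }g_{jl}=\frac{a_j-a_l}{a_j+a_l}.
\end{equation}

Given $i\in[L]$, write $c_j=a_j+\lambda_ib_j$ and $s_j=a_j-\lambda_ib_j$. Then $F^\pm_{jl}(i)=c_j\pm c_l$, and \eqref{factor} yields
\begin{equation}\label{identities}
g_{jl}=\frac{c_j-c_l}{s_j+s_l},\qquad s_j^2=c_j^2-4\lambda_ie.
\end{equation}
Note that $s_j\ne0$ and $s_j\ne\pm s_l$.

The maps $\varphi_l(\lambda)=(a_1-\lambda b_1)/(a_l-\lambda b_l)$, for $l=2,3$, are non-constant because $P_1\ne\pm P_l$. Also $h(\varphi_2)+h(\varphi_3)+\log X\ge H(\omega)$. Apply Lemma \ref{lem:mobius} to whichever has the larger height. For all but three indices $i$, we obtain
\begin{equation}\label{nondeg}
\max\{h(s_1/s_2),h(s_1/s_3)\}\ge\tfrac12c_0H(\omega).
\end{equation}

Now apply Lemma \ref{lem:content}, with independent randomness, to each of the six families $F^\pm_{jl}$. For each $\omega$, all but $6\delta L+3\le L/2$ indices $i$ satisfy \eqref{nondeg} and have probability at least $N^{-6\delta}$ that all six approximations succeed. By averaging, we can fix $i$, the six functions, and a set $\Omega'\subset\Omega$ with $|\Omega'|\ge\frac12N^{1-6\delta}$ on which \eqref{nondeg} holds and all six approximations succeed. By \eqref{contents}, for $\omega\in\Omega'$ each $\ell(g_{jl})$ is within distance $4\delta H(\omega)$ of a vector depending only on $(c_1,c_2,c_3)$.

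\begin{Claim}
Two triples in $\Omega'$ with the same $(c_1,c_2,c_3)$ have the same $e$.
\end{Claim}

Given $c_j$ and $e$, there are at most two choices for $P_j$. So the claim implies that $|\Omega'|\le8D^3$. Combining this with \eqref{triples} and $N\le|G|^3$, we get $|E|^2D^3\gg_\delta|G|^{3-18\delta}$, as required.

\begin{proof}[Proof of Claim]
Let the triples be $\omega$ and $\tilde\omega$, where $H:=H(\omega)\ge H(\tilde\omega)$. By \eqref{identities},
\[
\sigma_{jl}:=\frac{s_j+s_l}{\tilde s_j+\tilde s_l}=\frac{\tilde g_{jl}}{g_{jl}},\qquad\text{and so}\qquad h(\sigma_{jl})=\tfrac12\|\ell(\tilde g_{jl})-\ell(g_{jl})\|\le4\delta H.
\]
Suppose that $e\ne\tilde e$. Then $\Delta:=s_j^2-\tilde s_j^2=4\lambda_i(\tilde e-e)$ is non-zero and does not depend on $j$. With $u_j=s_j+\tilde s_j\ne0$, we have
\[
2s_j=u_j+\Delta/u_j,\qquad2\tilde s_j=u_j-\Delta/u_j.
\]
Put $\theta_{jl}=\Delta/(u_ju_l)$. Then
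\[
2(s_j+s_l)=(u_j+u_l)(1+\theta_{jl}),\qquad2(\tilde s_j+\tilde s_l)=(u_j+u_l)(1-\theta_{jl}),
\]
and both quantities are non-zero. Hence $\theta_{jl}=(\sigma_{jl}-1)/(\sigma_{jl}+1)$, which has height $O(\delta H+1)$. Direct substitution gives
\[
\frac{s_1}{s_2}=\frac{\theta_{23}+\theta_{12}\theta_{13}}{\theta_{13}+\theta_{12}\theta_{23}},\qquad
\frac{s_1}{s_3}=\frac{\theta_{23}+\theta_{12}\theta_{13}}{\theta_{12}+\theta_{13}\theta_{23}}.
\]
So both ratios have height $O(\delta H+1)$, with an absolute implied constant. Since $\delta$ is small and $H\ge\log X$ is large, this contradicts \eqref{nondeg}.
\end{proof}

\section{Proof of Theorem \ref{thm:cubic}}\label{sec:cubic}

Choose $\delta$, $L$, $J$ and $X$ as before. For $P=(a,b)\in G$, write
\[
c_i=a+\lambda_ib,\qquad F_P(T)=a+XbT+bT^2,\qquad H(P)=h(a:b)+\log X.
\]
On the line $c_i=0$, a product of three other forms is at most three-to-one. We may therefore assume that no $c_i$ vanishes on $G$, and that $N=|G|$ is large.

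For fixed $j$ and $l$, apply Lemma \ref{lem:content} to the polynomials $c_jc_lF_P$, which have height at most $H(P)$. The value at $i$ is $z=c_ic_jc_l$, and
\[
\cont(c_jc_lF_P)-\ell(z)=\cont(F_P)-\ell(c_i).
\]
So a successful application recovers $\cont(F_P)-\ell(c_i)$ from $z$, with error at most $\delta H(P)$. Do the same, independently, with $j$ and with $l$ in the role of $i$.

For $i\ne j$, the M\"obius map
\[
\varphi(\lambda)=\frac{(\lambda_j-\lambda)c_i}{(\lambda-\lambda_i)c_j}
\]
satisfies $h(\varphi)\ge h(c_i/c_j)\ge h(a:b)-O(\log X)$. By Lemma \ref{lem:mobius}, all but $O(1)$ indices $l$ satisfy
\begin{equation}\label{nondeg2}
h(\varphi(\lambda_l))\gg H(P).
\end{equation}

For each $P$, the triples $(i,j,l)$ which have a repeated index, violate \eqref{nondeg2}, or are exceptional in one of the three applications of Lemma \ref{lem:content} form a proportion at most $3\delta+O(1/L)\le1/2$. By averaging, we can fix distinct $i,j,l$ and a set $G'\subset G$ with $|G'|\ge\frac12N^{1-3\delta}$ with the following property. For $P\in G'$, the bound \eqref{nondeg2} holds, and each of $\ell(c_i/c_l)$ and $\ell(c_j/c_l)$ is within distance $2\delta H(P)$ of a vector depending only on $z$.

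Let $P,\tilde P\in G'$ have the same $z$, with $H(P)\ge H(\tilde P)$, and put $\sigma_m=\tilde c_m/c_m$. Then $\sigma_i/\sigma_l$ and $\sigma_j/\sigma_l$ have height at most $2\delta H(P)$. The identity
\[
(\lambda_j-\lambda_l)c_i+(\lambda_l-\lambda_i)c_j+(\lambda_i-\lambda_j)c_l=0
\]
holds for both points. Eliminating $c_l$ gives
\[
(\lambda_j-\lambda_l)c_i(\sigma_i-\sigma_l)+(\lambda_l-\lambda_i)c_j(\sigma_j-\sigma_l)=0.
\]
If $\sigma_i\ne\sigma_l$, then $\varphi(\lambda_l)=-(\sigma_j-\sigma_l)/(\sigma_i-\sigma_l)$ has height $O(\delta H(P)+1)$, contrary to \eqref{nondeg2}. Hence $\sigma_i=\sigma_j=\sigma_l$, so $\tilde P=\sigma_iP$ and $\sigma_i^3=1$. Thus $z$ takes at least $|G'|/3\gg N^{1-3\delta}$ values. \qed

\section{Constructions}\label{sec:constructions}

The following example, of the kind used in \cite{ARS} and \cite{RNW}, shows that the exponents in Theorem \ref{thm:ratio} and Corollary \ref{cor:pencils} are optimal.

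\begin{Theorem}\label{thm:sharp}
For all $m,n\in\mathbb N$, there are $A\subset\Q\setminus\{0\}$ and $G\subset A\times A$ such that, for every $k$,
\[
|G|=m^2n,\qquad|A/_GA|\le m^2,\qquad D_k(G)\le(k+1)mn.
\]
In particular, $|A/_GA|D_k(G)^2\ll_k|G|^2$. When $m=n$, we have $\max\{D_k(G),|A/_GA|\}\ll_k|G|^{2/3}$.
\end{Theorem}

\begin{proof}
Let $W$ be a set of $n$ primes larger than $m$, and take
\[
A=\Big\{\frac uw:u\in[m],\ w\in W\Big\},\qquad G=\Big\{\Big(\frac uw,\frac vw\Big):u,v\in[m],\ w\in W\Big\}.
\]
The fractions are in lowest terms, so $|G|=m^2n$. Each ratio has the form $u/v$. Each dilated sum has the form $(u+\lambda v)/w$, with numerator in $[(k+1)m]$.
\end{proof}

For Corollary \ref{cor:shift}, take the pairs $(a,b)=(v/w,u/v)$, with $u,v\in[m]$ coprime and $w\in W$. Then $|G|\gg m^2n$ and $|B|\le m^2$, while $a(b+\lambda)=(u+\lambda v)/w$ takes $O_k(mn)$ values. Finally, the construction from \cite{ARS2}, as presented in \cite[Section 4]{RN}, works for all $\lambda\in[k]$ at once. Hence the exponent $3/5$ in Theorem \ref{thm:product} cannot be raised above $3/4$ for any $k$.

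\begin{thebibliography}{99}

\bibitem{ARS} N. Alon, I. Z. Ruzsa and J. Solymosi, \emph{Sums, products, and ratios along the edges of a graph}, Publ. Mat. 64 (2020).

\bibitem{ARS2} N. Alon, I. Z. Ruzsa and J. Solymosi, \emph{On sums and products along the edges, II}, arXiv preprint (2020).

\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{BC} J. Bourgain and M.-C. Chang, \emph{On the size of $k$-fold sum and product sets of integers}, J. Amer. Math. Soc. 17 (2004).

\bibitem{Chang2} M.-C. Chang, \emph{The Erd\H{o}s--Szemer\'edi problem on sum set and product set}, Ann. of Math. 157 (2003).

\bibitem{Chang} M.-C. Chang, \emph{On problems of Erd\H{o}s and Rudin}, J. Funct. Anal. 207 (2004).

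\bibitem{CS} M.-C. Chang and J. Solymosi, \emph{Sum-product theorems and incidence geometry}, J. Eur. Math. Soc. 9 (2007).

\bibitem{OAI} OpenAI, \emph{The weak pinned planar distance theorem}, preprint (2026), \url{github.com/openai/math}.

\bibitem{PZ} D. P\'alv\"olgyi and D. Zhelezov, \emph{Query complexity and the polynomial Freiman--Ruzsa conjecture}, Adv. Math. 392 (2021).

\bibitem{RSdZ} O. E. Raz, M. Sharir and F. de Zeeuw, \emph{Polynomials vanishing on Cartesian products: the Elekes--Szab\'o theorem revisited}, Duke Math. J. 165 (2016).

\bibitem{RN} O. Roche-Newton, \emph{Sums, products and dilates on sparse graphs}, arXiv preprint (2020).

\bibitem{RNW} O. Roche-Newton and A. Warren, \emph{Improved bounds for pencils of lines}, Proc. Amer. Math. Soc. 149 (2021).

\bibitem{Sol} J. Solymosi, \emph{Bounding multiplicative energy by the sumset}, Adv. Math. 222 (2009).

\bibitem{SZ} J. Solymosi and J. Zahl, \emph{Improved Elekes--Szab\'o type estimates using proximity}, J. Combin. Theory Ser. A 201 (2024).

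\end{thebibliography}

\end{document}
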